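\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=red]{hyperref}

\title{Strong symplectic foliations of rank two on odd-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\newcommand{\defin}[1]{\textbf{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\maketitle

\begin{abstract}
Novikov's theorem excludes taut foliations from many $3$-manifolds, and strong symplectic foliations have been proposed as the class for which such obstructions might survive in higher dimensions. We prove a general existence theorem for leaves of dimension two. Every closed manifold of odd dimension at least $13$ with two independent vector fields carries a smooth foliation by surfaces on which an exact $2$-form is positive. In particular, every closed orientable manifold of dimension $4k+3\geq 15$ has a taut foliation by hyperbolic surfaces. We also determine which spheres carry a strong symplectic foliation of rank two.

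The main tool is a way of filling holes in a foliation without Reeb components. It adds genus to the leaves along a system of linked closed transversals, and does not change the ambient manifold.
\end{abstract}

\section{Introduction}

By a theorem of Thurston \cite{Thu74b}, every $2$-plane field on a closed manifold of dimension at least $4$ can be deformed into a foliation. His construction uses Reeb components, so the foliations it produces are in general not taut. We ask whether this is a defect of the method or reflects the topology of the manifold.

Throughout, everything is smooth and foliations have oriented leaves.

\subsection{Taut foliations in dimension 3}

A foliation by surfaces is \defin{taut} if some Riemannian metric makes all its leaves minimal. In dimension $3$ this condition strongly restricts the manifold.

\begin{theorem}[Novikov \cite{Nov}]\label{thm:novikov}
Every foliation by surfaces of a closed orientable $3$-manifold with finite fundamental group has a Reeb component. In particular it has a compact leaf and is not taut.
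\end{theorem}

\subsection{Strong symplectic foliations}

A symplectic foliation $(\cF,\omega)$, of any codimension, is \defin{strong} if $\omega$ extends to a $2$-form $\Omega$ on the ambient manifold such that $\d\Omega(X,Y,\cdot)=0$ whenever $X$ and $Y$ are tangent to $\cF$. We call it \defin{exact} if $\Omega$ can be chosen exact. Exact foliations are strong. By the criterion of Rummler and Sullivan \cite{Rum,Sul79}, a foliation of rank $2$ admits a strong symplectic structure if and only if it is taut.

In codimension $1$ and dimension at least $4$, tautness alone does not restrict the manifold \cite{Mei}. Strong symplectic foliations were proposed as a more rigid substitute \cite{MT,Ven,GNT}. Gironella, Niederkr\"uger and Toussaint \cite{GNT} proved that, in every codimension, they contain no non-trivial Lagrangian vanishing cycle, and they raised the prospect of topological obstructions on the ambient manifold. See \cite{GY} for more recent rigidity results.

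For rank $2$, the setting of Novikov's theorem itself, we know of no earlier general existence or non-existence theorem in codimension greater than $1$. The problem is discussed for $4$-manifolds by Scorpan \cite{Sco}. The difficulty is that part of the rigidity does persist. Vanishing cycles obstruct tautness in every codimension \cite{Sul76,GNT}, and this rules out the local fillings on which Thurston's proof relies.

\subsection{Existence results}

Our main result shows that this rigidity leaves no trace on a very large class of manifolds.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of odd dimension at least $13$ that has two everywhere linearly independent vector fields. Then $M$ carries an exact symplectic foliation of rank $2$.
\end{theorem}

There is no assumption on the fundamental group. The foliation is taut. It has no transverse invariant measure, hence no compact leaf, and all its leaves are conformally hyperbolic \cite{Can}.

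Every closed orientable manifold of dimension $4k+3$ has two independent vector fields \cite{Tho}. We obtain the following contrast with Theorem~\ref{thm:novikov}.

\begin{corollary}\label{cor:all}
Every closed orientable manifold of dimension $4k+3\geq 15$ carries an exact symplectic foliation of rank $2$.
\end{corollary}

For spheres, a separate and much shorter argument covers the remaining dimensions.

\begin{theorem}\label{thm:spheres}
For $m\geq 3$, the sphere $\S^m$ carries a strong symplectic foliation of rank $2$ if and only if $m\equiv 3 \pmod 4$ and $m\neq 3$. In that case it carries an exact one, given by a locally free action of the group of orientation-preserving affine maps of $\R$.
\end{theorem}

Higher ranks follow by taking products. A product of $n$ manifolds as in Theorem~\ref{thm:main} has an exact symplectic foliation of rank $2n$. The product of one such manifold with a closed symplectic $(2n-2)$-manifold has a strong one.

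\begin{remark}
Theorem~\ref{thm:main} is not an h-principle, since we do not control the homotopy class of the plane field. It also leaves open the even dimensions and, apart from spheres, the dimensions $5,7,9,11$. Parity is used only in Lemma~\ref{lem:splitting}, and the bound $13$ only in Proposition~\ref{prop:folds}.
\end{remark}

\subsection{Filling holes and the proof of the main theorem}

The heart of the article is the following replacement for the Reeb component.

\begin{proposition}\label{prop:filling}
Let $T$ be a closed connected manifold of odd dimension at least $3$. Every germ along $\partial\D^2\times T$ of a rank $2$ foliation transverse to the fibers $\{z\}\times T$ extends to a foliation of $\D^2\times T$ all of whose leaves meet the boundary.
\end{proposition}

This is false for $T=\S^1$. Otherwise two such solid tori, with irrational linear foliations on their boundaries, would glue to a foliation of $\S^3$ without compact leaves.

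To prove the proposition we use holonomy to create closed transversals. Each piece of holonomy has a singularity, and we arrange that every singularity lies on one of the transversals so created. Keeping these transversals disjoint is possible because, in odd dimensions, the spines of a handlebody splitting can be displaced from themselves. This fact was used by Burago--Ivanov--Polterovich and Tsuboi \cite{BIP,Tsu} to bound commutator lengths.

We then absorb the singularities by adding genus to the leaves along the transversals. This is the knot surgery of Fintushel and Stern \cite{FS}, and we show that in our situation it does not change the manifold. The mechanism resembles the one that dissolves knot surgered $4$-manifolds after stabilization \cite{Bay}. Holes, and the use of diffeomorphism groups to fill them, come from Thurston \cite{Thu74b}.

For Theorem~\ref{thm:main} we map $M$ to the plane with controlled singularities, using Eliashberg's folding theorem and Asimov's round handles. We foliate a neighborhood of the singular fibers by means of geodesic and horocycle flows. What remains is a union of holes $\D^2\times T$, which Proposition~\ref{prop:filling} fills.

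\section{Holes and their fillings}\label{sec:holes}

Let $T$ be a closed connected manifold of positive dimension, and let $\cG(T)$ be the universal cover of the identity component $\Diff_0(T)$. By a \emph{ball} $B\subset T$ we mean the interior of an embedded closed disc of full dimension. We write $\cG_c(B)$ for the universal cover of the identity component of the group of compactly supported diffeomorphisms of $B$. It maps naturally to $\cG(T)$.

\begin{theorem}[Thurston \cite{Thu74a}, see {\cite[Chapter 2]{Ban}}]\label{thm:thurston}
The group $\Diff_0(T)$ is simple. Every element of $\cG(T)$ is a product of commutators $[a,b]$, each with $a,b\in\cG_c(B)$ for some ball $B\subset T$. In particular $\cG(T)$ is perfect.
\end{theorem}

Let $A$ be a compact connected oriented surface with non-empty boundary. A \defin{flat connection} on $A\times T$ is a rank $2$ foliation transverse to the fibers $\{z\}\times T$, oriented by the projection to $A$. Each of its leaves covers $A$, and parallel transport defines its holonomy $\pi_1(A)\to\cG(T)$.

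Since $A$ retracts onto a graph, every homomorphism is a holonomy. Moreover, the germ of the connection along a boundary circle can be prescribed, provided that its holonomy lies in the right conjugacy class. The same holds with $\cG_c(B)$ in place of $\cG(T)$, for connections on $A\times B$ that are trivial outside a compact set.

\begin{definition}
A \defin{hole} with core $T$ is the manifold $\D^2\times T$ with a germ of flat connection along its boundary. A \defin{filling} of the hole is a foliation of $\D^2\times T$ that extends the germ, with its orientation, and all of whose leaves meet the boundary.
\end{definition}

Whether a hole has a filling depends only on the conjugacy class of its holonomy in $\cG(T)$.

\begin{lemma}\label{lem:one_hole}
Suppose that some hole with core $T$ has a filling, and that its holonomy has non-trivial image in $\Diff_0(T)$. Then every hole with core $T$ has a filling.
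\end{lemma}

\begin{proof}
Let $\mathcal N\subset\cG(T)$ be the set of holonomies of holes with a filling. It is invariant under conjugation. It is closed under products, as one sees by gluing two fillings to a flat connection over a pair of pants. It is closed under inverses: reflect the disc and reverse the orientation of the leaves.

So $\mathcal N$ is a normal subgroup, and by simplicity it surjects onto $\Diff_0(T)$. The kernel of $\cG(T)\to\Diff_0(T)$ is central, so $\cG(T)/\mathcal N$ is abelian. Since $\cG(T)$ is perfect, this quotient is trivial.
\end{proof}

\section{Adding genus to the leaves}\label{sec:genus}

Let $E$ be the exterior of the square knot. This knot is slice, and $E$ fibers over $\S^1$ with fiber a surface $F$ of genus $2$ with one boundary circle. We identify $\partial E$ with $\S^1\times\partial\D^2$ so that $\S^1\times\{*\}$ is a meridian and the circles $\{*\}\times\partial\D^2$ bound the fibers.

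\begin{definition}
Let $V$ be a compact connected manifold. Consider finitely many disjoint tubes $\Sigma_i\times\S^1\times\D^2$ of codimension $0$ in its interior, with $\Sigma_i$ closed and connected. Let $V_0$ be the complement of their interiors, and let $\mu_i\subset\partial V_0$ be the loop $\{*\}\times\S^1\times\{*\}$. The tubes are \defin{admissible} if, for every $i$,
\begin{enumerate}
\item $\mu_i$ is null-homotopic in $V$;
\item there is a loop $\alpha_i$ in $\Sigma_i\times\{*\}\times\{*\}$ such that $\alpha_i\mu_i$ is null-homotopic in $V_0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:knot}
If the tubes are admissible and $\dim V\geq 5$, then
\[
V'=V_0\cup\bigcup_i(\Sigma_i\times E)
\]
is diffeomorphic to $V$, by a diffeomorphism that is the identity near $\partial V$.
\end{lemma}

\begin{proof}
Let $C$ be the exterior of a concordance from the square knot to the unknot. It is a cobordism from $E$ to $\S^1\times\D^2$, trivial along the boundary, and both ends include into it by isomorphisms on integral homology. Thus
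\[
W=(V_0\times[0,1])\cup\bigcup_i(\Sigma_i\times C)
\]
is a cobordism from $V'$ to $V$, trivial along $\partial V$. We show that it is an s-cobordism.

Let $Z$ be one of $E$, $C$ and $\S^1\times\D^2$. The group $\pi_1(Z)$ is normally generated by the meridian, and its abelianization is $\Z$. By van Kampen's theorem, the fundamental group of the corresponding space $V'$, $W$ or $V$ is the amalgam of $\pi_1(V_0)$ with the groups $\pi_1(\Sigma_i)\times\pi_1(Z)$.

In this amalgam $\mu_i=\alpha_i^{-1}$, so $\mu_i$ commutes with the image of the $i$-th copy of $\pi_1(Z)$. As $\mu_i$ normally generates that image, the image is cyclic. We may therefore replace each $\pi_1(Z)$ by its abelianization without changing the amalgam, which is then the same for the three choices of $Z$. So both ends of $W$ induce isomorphisms onto $\pi=\pi_1(W)$.

By condition (1), each copy of $\pi_1(C)$ maps trivially to $\pi$. The cellular chain complex of $(W,V')$ with coefficients in $\Z\pi$ is therefore
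\[
\bigoplus_i C_*(\Sigma_i;\Z\pi)\otimes_\Z C_*(C,E;\Z)\;.
\]
The second factor is a based acyclic complex over $\Z$. After a change of basis over $\Z$, it is a sum of complexes $\Z\xrightarrow{\,1\,}\Z$. Hence the whole complex is acyclic and has zero Whitehead torsion. The same argument applies to $(W,V)$. Since $\dim W\geq 6$, the s-cobordism theorem \cite{Ker} concludes the proof.
\end{proof}

\begin{proposition}\label{prop:genus}
Let $\dim V\geq 5$ and let the tubes be admissible. Suppose that $V_0$ carries a rank $2$ foliation all of whose leaves meet $\partial V$, and for which the $i$-th tube is a hole with core $\Sigma_i\times\S^1$. Then $V$ carries a foliation with the same germ along $\partial V$, all of whose leaves meet $\partial V$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:thurston}, the holonomy of each hole is a product of commutators of elements supported in balls. Extend the foliation into the tube by a flat connection over a disc with several smaller discs removed, one for each commutator. The thinner tubes that remain are parallel copies of the original one, and they again form an admissible family. All leaves still meet $\partial V$. So we may assume that each hole has holonomy $[a,b]$, with $a,b\in\cG_c(B)$ for a ball $B\subset\Sigma_i\times\S^1$.

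Now $\Sigma_i\times E$ is a bundle over $\Sigma_i\times\S^1$ with fiber $F$, trivialized along the boundary. Foliate it by its fibers. Over $B$ it is a product $F\times B$, compatibly with the boundary trivialization. There we replace the fibers by a flat connection on $F\times B\to F$, trivial outside a compact set, whose holonomy sends $\partial F$ to $[a,b]$. This is possible because $F$ has positive genus.

The resulting foliation of $\Sigma_i\times E$ can be matched with the germ of the hole, and all its leaves meet the boundary. We obtain a foliation of $V'$ all of whose leaves meet $\partial V$. Lemma~\ref{lem:knot} carries it to $V$.
\end{proof}

\section{Filling holes with odd-dimensional core}\label{sec:filling}

In this section $T$ is closed and connected, of dimension $q=2j+1\geq 3$. By Lemma~\ref{lem:one_hole}, Proposition~\ref{prop:filling} will follow once we fill one hole with non-trivial holonomy.

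\subsection{A displaceable splitting}

\begin{lemma}\label{lem:splitting}
There is a closed connected separating hypersurface $\Sigma\subset T$, with a neighborhood $\Sigma\times(-6,6)$ whose second coordinate we call $r$, such that the following hold.
\begin{enumerate}
\item The compact set $N=T\setminus\{|r|<1\}$ satisfies $\tau(N)\cap N=\emptyset$ for some diffeomorphism $\tau$ of $T$.
\item There are a loop $\alpha$ in $\Sigma$ and a map $\kappa\colon\Sigma\to\S^1$ of degree $1$ on $\alpha$, such that $\alpha$ is null-homotopic in the part of $T$ on the positive side of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a self-indexing Morse function with one minimum and one maximum, and a gradient-like vector field. Its level $\Sigma_0$ at height $j+\frac12$ is connected. The trajectories through $\Sigma_0$ sweep out an open set $\Sigma_0\times\R$, with second coordinate $t$. The complement $K$ of this set is a finite union of descending and ascending manifolds of dimension at most $j$.

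Let $\ell=\{x\}\times\R$ be one of these trajectories. The set $K\cup\ell$ is compact, and it is a finite union of manifolds of dimension at most $j<q/2$. By transversality some diffeomorphism $\tau$ displaces it from itself, and hence displaces an open neighborhood $O$ of it.

For $R$ large and a small disc $\Delta\subset\Sigma_0$ around $x$, the set $O$ contains $K\cup\{|t|\geq R\}$ and the box $\Delta\times[-R-2,R+2]$. Modify $t$ inside this box by creating a cancelling pair of critical points of indices $1$ and $2$, with values $-R-1$ and $R+1$. For the new function, the region $\{|t|\leq R\}$ is a product with cross-section $\Sigma=\Sigma_0\#(\S^1\times\S^{q-2})$, and the closure of its complement lies in $O$. Parametrize this region as $\Sigma\times[-1,1]$ and extend it by collars. This gives (1).

For (2), let $\alpha$ be the attaching circle of the new $2$-handle. Let $\kappa$ be dual to the belt sphere of the new $1$-handle, which $\alpha$ meets once.
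\end{proof}

\subsection{A flat connection with four singularities}

Choose vector fields $u=u(r)\,\partial_r$ and $v=v(r)\,\partial_r$ on $T$ as follows:
\begin{itemize}
\item $u$ is supported in $\{|r|<3\}$, and its time $1$ flow sends $r=-\frac52$ to $r=\frac52$;
\item $v$ is supported in $\{1<|r|<5\}$, and its time $1$ flow sends $r=-4$ to $r=-2$, and $r=2$ to $r=4$.
\end{itemize}
Put $u'=\tau_*u$ and $v'=\tau_*v$. Since $N$ and $\tau(N)$ are disjoint,
\begin{equation}\label{eq:supports}
\supp u\,\cup\,\supp v'\subset\{|r|<3\}\;,\qquad
\supp u'\,\cup\,\supp v\subset\tau(\{|r|<3\})\;.
\end{equation}

For each $w\in\{u,v,u',v'\}$ choose a point $p_w$ in the interior of $\D^2$ and a thin closed angular sector, or \emph{wedge}, running from $p_w$ to $\partial\D^2$. We take the four wedges disjoint. Let $\beta_w$ be a closed $1$-form on $\D^2\setminus\{p_w\}$ that is supported in the wedge, has period $1$ around $p_w$, and vanishes on the rays from $p_w$.

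Lift each tangent vector $\zeta$ of $\D^2$ to
\[
\zeta+\sum_w\beta_w(\zeta)\,w\;.
\]
The forms $\beta_w$ are closed and have disjoint supports, so these lifts span a foliation $\cF_1$. It is transverse to the fibers, and it is defined on all of $\D^2\times T$ except the four sets $\{p_w\}\times\supp w$.

The holonomy along $\partial\D^2$ is the product of the four time $1$ flows. After perturbing $u$ near the edge of its support if necessary, we may assume that this product is not the identity.

\subsection{Closed transversals through the singularities}

Let $w\in\{u,v'\}$. Choose a smooth loop $\gamma$ in the interior of $\D^2$ that is constant, equal to $p_w$, on a closed interval $I$, and is immersed elsewhere. We require that, after leaving $p_w$, it cross positively the wedges of $v$, $u$ and $v$, in this order, and otherwise avoid all wedges until it returns to $p_w$. Such a loop exists because the complement of the wedges is connected.

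Next choose a smooth function $\rho\colon\S^1\to(-6,6)$ with
\begin{equation}\label{eq:transverse}
\dot\rho<\beta_u(\dot\gamma)\,u(\rho)+\beta_v(\dot\gamma)\,v(\rho)\;,
\end{equation}
where the right-hand side is taken to be zero on $I$. We obtain it from the itinerary
\[
\tfrac72\ \overset{I}{\searrow}\ -\tfrac72\ \searrow\ -4\ \xrightarrow{\,v\,}\ -2\ \searrow\ -\tfrac52\ \xrightarrow{\,u\,}\ \tfrac52\ \searrow\ 2\ \xrightarrow{\,v\,}\ 4\ \searrow\ \tfrac72\;.
\]
Here $\searrow$ denotes a strictly decreasing piece, and a horizontal arrow denotes parallel transport across a wedge. Adding a small negative drift to the parallel transports, and compensating on the decreasing pieces, makes \eqref{eq:transverse} strict everywhere. Note that $|\rho|>1$ whenever $\gamma$ is outside the wedges.

Define
\[
\Theta_w\colon\Sigma\times\S^1\to\D^2\times T\;,\qquad (x,s)\mapsto\bigl(\gamma(s),(x,\rho(s))\bigr)\;.
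\]
By \eqref{eq:transverse}, this is an immersion, transverse to $\cF_1$ wherever $\cF_1$ is defined. By \eqref{eq:supports}, the vertical piece $\Theta_w(\Sigma\times I)$ contains the singular set $\{p_w\}\times\supp w$ in its interior.

Exchanging primed and unprimed vector fields, and using the neighborhood $\tau(\Sigma\times(-6,6))$, we obtain in the same way $\Theta_w$ for $w\in\{u',v\}$. We say that these two immersions are of the second type.

\begin{lemma}\label{lem:disjoint}
The four maps $\Theta_w$ can be chosen to be embeddings with disjoint images.
\end{lemma}

\begin{proof}
Put the loops in general position, so that their passages through the wedges are pairwise disjoint and they have finitely many crossings and self-crossings, all outside the wedges. Intersections can occur only over these crossings.

Over a crossing of two strands of the same type we see two levels of the same function, $r$ or $r\circ\tau^{-1}$. They are distinct after a small perturbation of $\rho$. Over a crossing of strands of different types, one strand lies in $N$ and the other in $\tau(N)$, and these sets are disjoint.
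\end{proof}

\subsection{Proof of Proposition~\ref{prop:filling}}

We first choose thin disjoint tubes around the $\Theta_w$. Through a point of $\Theta_w(\Sigma\times I)$, take the disc $\D_\epsilon(p_w)\times\{*\}$. Through any other point $\Theta_w(x,s)$, take the lift to $\cF_1$ of the disc $\D_\epsilon(\gamma(s))$. The two prescriptions agree near $\Sigma\times\partial I$, where $\cF_1$ is the trivial connection. This gives tubes $\Sigma\times\S^1\times\D_\epsilon$ containing all the singular sets.

On each tube minus its core, $\cF_1$ is a flat connection over $\D_\epsilon\setminus\{0\}$ for which the radial segments are horizontal. In particular the tubes are holes.

Let $V=\D^2\times T$ and let $V_0$ be the complement of the tubes. Every point of $V_0$ is joined to $\partial V$ by a path in a leaf of $\cF_1$. We may choose this path to avoid the cores of the tubes, and then push it radially out of the tubes within its leaf. So all leaves of $\cF_1|_{V_0}$ meet $\partial V$.

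It remains to check admissibility. We treat a tube of the first type; the second type is symmetric. The loop $\mu=\{x\}\times\S^1\times\{*\}$ is null-homotopic in $V$, because it is homotopic to a loop in $\D^2\times\{x\}\times(-6,6)$.

Choose a point $z=\gamma(s_0)$ that is outside the wedges and is not a crossing. For $\epsilon$ small, the tubes meet the fiber $\{z\}\times T$ in just one thin slab $\Sigma\times[r_0,r_1]$. Near $z$, the point of the tube with coordinates $(x,s,\zeta)$ is $(\gamma(s)+\zeta,(x,\rho(s)))$. Hence the loop $\{z\}\times\alpha\times\{r_1\}$ has the form $\alpha\times\{s_1\}\times\{\zeta_1\}$ on the boundary of the tube. By Lemma~\ref{lem:splitting}(2), it is null-homotopic in the part of $\{z\}\times T$ above the slab, and so in $V_0$.

Now reparametrize the core by $(x,s)\mapsto(x,s+\kappa(x))$. This leaves $\mu$ unchanged, and in the new coordinates the null-homotopic loop is $\alpha\mu$. The tubes are therefore admissible.

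Since $\dim V\geq 5$, Proposition~\ref{prop:genus} gives a filling of the hole $\D^2\times T$ with the germ of $\cF_1$ along its boundary. Its holonomy is non-trivial in $\Diff_0(T)$, so Lemma~\ref{lem:one_hole} concludes the proof. \qed

\section{Maps to the plane with hyperbolic folds}\label{sec:folds}

Fix a cocompact lattice $\Lambda\subset\mathrm{PSL}_2(\R)$ and put $P=\Lambda\backslash\mathrm{PSL}_2(\R)$. This closed orientable $3$-manifold has two independent vector fields $X_P$ and $Y_P$ with $[X_P,Y_P]=Y_P$. They generate the geodesic flow and a horocycle flow.

\begin{definition}
A \defin{hyperbolic fold} of a map $f\colon M\to\R^2$ is a submanifold $\S^1\times P$ with a neighborhood $\S^1\times P\times O$, where $O$ is a neighborhood of $0$ in some $\R^i\times\R^l$, on which
\[
f(\theta,p,x,y)=\iota\bigl(\theta,|y|^2-|x|^2\bigr)
\]
for an embedding $\iota\colon\S^1\times(-\epsilon,\epsilon)\to\R^2$.
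\end{definition}

\begin{proposition}\label{prop:folds}
Let $M$ be a closed manifold of dimension $q+2\geq 13$ with two independent vector fields. There is a map $f\colon M\to\R^2$ whose singular set is a finite disjoint union of hyperbolic folds, with pairwise transverse image curves.
\end{proposition}

We start from the following h-principle.

\begin{theorem}[Eliashberg \cite{Eli}, see {\cite[Section 2]{EGM}}]\label{thm:folding}
Let $M$ be a closed manifold of dimension $q+2>2$ with a fiberwise surjective linear map $TM\to\R^2$. There is a map $M\to\R^2$ that is a submersion outside finitely many disjoint open sets, on each of which it is equivalent to the restriction of
\[
\S^1\times\R\times\R^q\to\S^1\times\R\;,\qquad(\theta,z,x)\mapsto\bigl(\theta,z^3-3z+Q(x)\bigr)
\]
to a neighborhood of $\S^1\times[-1,1]\times\{0\}$, for some non-degenerate quadratic form $Q$.
\end{theorem}

We will modify the function $z^3-3z+Q(x)$ in two steps. By a \emph{critical circle} of a function in dimension $q+1$ we mean a circle near which the function is $\mathrm{const}-|x|^2+|y|^2$, in coordinates $\S^1\times\R^i\times\R^{q-i}$.

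\subsection{From critical points to circles}

We use Asimov's fundamental lemma on round handles \cite{Asi}. Suppose that a cobordism consists of an $i$-handle and an $(i+1)$-handle with disjoint attaching regions, where $i\geq1$, and that the level reached after the $i$-handle is connected. Then the cobordism consists of a single round $i$-handle, that is, it carries a function whose critical set is one critical circle.

The proof pushes a finger of the second attaching sphere across the belt sphere of the first handle. This takes place in the interior of a level, so the lemma also holds for cobordisms with a trivial lateral boundary, relative to that boundary.

\begin{lemma}\label{lem:round}
Let $q\geq 11$ and $g(z,x)=z^3-3z+Q(x)$. Let $O$ be a neighborhood of $J=[-1,1]\times\{0\}$ in $\R\times\R^q$, and let $\delta>0$. One can change $g$ on a compact subset of $O$, with new values in $(-2-\delta,2+\delta)$, so that its critical set consists of two critical circles.
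\end{lemma}

\begin{proof}
Let $j$ be the index of $Q$. After changing the signs of $g$ and $z$, we may assume $j\leq q/2$. The critical points of $g$ are $p=(1,0)$, of index $j$ and value $-2$, and $p'=(-1,0)$, of index $j+1$ and value $2$. The interior of $J$ is a gradient line joining them.

For small $\eta$, take standard Morse neighborhoods of $p$ and $p'$ inside $O$. They are bounded laterally by gradient lines, and above and below by the levels at distance $3\eta$ from the critical value. Take also a thin flow box around $J\cap\{|g|\leq 2-\eta\}$. In this box create a cancelling pair of critical points $a,a'$ of indices $j+1$ and $j+2$, and move their values to $-2+2\eta$ and $2-2\eta$, as in \cite{Mil65}. Call the new function $h$.

Inside the union of the two Morse neighborhoods and the box, the sets
\[
\{h\leq-2+3\eta\}\qquad\text{and}\qquad\{h\geq 2-3\eta\}
\]
are disjoint cobordisms with trivial lateral boundary. We claim that each is a single round handle.

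The first contains $p$ and $a$. The level between them is $\D^j\times\S^{q-j}$, which is connected, and the attaching sphere of $a$ lies in a small ball of this level. If $j\geq1$, this ball can be moved off the belt sphere of $p$, and Asimov's lemma applies. If $j=0$, the cobordism is a ball with an orientable $1$-handle, which is a round $0$-handle.

The second contains $a'$ and then $p'$, of indices $j+2$ and $j+1$. By general position the two handles can be attached disjointly. The level reached after attaching only the $(j+1)$-handle is obtained from the top level $\D^{j+1}\times\S^{q-j-1}$ by surgery along a sphere of codimension $j+2\geq 2$. It is thus connected, and Asimov's lemma applies again.

On each of the two cobordisms, replace $h$ by a function with one critical circle and the same germ along the boundary.
\end{proof}

\subsection{From circles to copies of $P$}

The next lemma uses the mapping torus trick of \cite{Mat}.

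\begin{lemma}\label{lem:circle}
There is a Morse--Bott function $\phi$ on $\S^1\times\R^6$, equal to $|y|^2$ for $|y|\geq1$, whose critical set consists of two copies of $P$ with trivial positive and negative normal bundles.
\end{lemma}

\begin{proof}
The manifold $P$ embeds in $\R^5$ \cite{Hir}, necessarily with trivial normal bundle. So $P\times\D^3$ embeds in a $6$-ball. Attach $P\times\D^3\times[0,1]$ to $P\times\D^4$ along two disjoint embeddings of $P\times\D^3$ into $P\times\S^3$. The first is the product of $P$ with a disc in $\S^3$. The second has image in a ball, and is oriented so that the resulting $7$-manifold $U$ is orientable.

Then $U$ is homotopy equivalent to the mapping torus of a constant map $P\to P$, and hence to $\S^1$. It has a handle decomposition with indices at most $4$, so $\partial U$ is connected and $\pi_1(\partial U)\to\pi_1(U)$ is an isomorphism. The complement in $U$ of a tubular neighborhood of a generating circle is therefore an h-cobordism with fundamental group $\Z$. The Whitehead group of $\Z$ is trivial, so $U\cong\S^1\times\D^6$.

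The decomposition of $U$ defines a Morse--Bott function with critical manifolds $P$ of indices $0$ and $1$, constant and regular along $\partial U$. It remains to normalize it near the boundary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:folds}]
The two vector fields and a metric give a surjection $TM\to\R^2$. Apply Theorem~\ref{thm:folding}, and then Lemma~\ref{lem:round} in each of the finitely many charts, independently of $\theta$. In each chart the map is now $(\theta,h)$ followed by an embedding of an annulus, where $h$ has only critical circles.

Consider one such circle. Since $q\geq 11$, either its positive or its negative normal bundle has rank at least $6$. Up to changing the sign of $h$, we can write
\[
h=\mathrm{const}+|y|^2+Q'(x)\;,\qquad (\vartheta,y,x)\in\S^1\times\R^6\times\R^{q-6}\;,
\]
with $Q'$ non-degenerate. Let $\chi(x)$ be a cut-off function with small support, equal to $1$ near $0$, and add to $h$ the term
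\[
\chi(x)\,\bigl(\epsilon^2\phi(\vartheta,y/\epsilon)-|y|^2\bigr)\;.
\]
This term is supported in $\{|y|\leq\epsilon\}$ and has $C^1$-norm $O(\epsilon)$. For small $\epsilon$ it creates no critical points where $\chi$ is not locally constant. Where $\chi=1$, the new critical set consists of two copies of $P$, and these give hyperbolic folds.

Finally, the critical value of each copy of $P$ can be changed slightly without changing the critical set. Doing this one fold at a time, Sard's theorem makes the image curves pairwise transverse.
\end{proof}

\subsection{The foliation near the singular fibers}

Let $f$ be as in Proposition~\ref{prop:folds}, and let $S$ be its singular set.

\begin{lemma}\label{lem:local}
A neighborhood of $S$ carries an exact symplectic foliation $\cF_0$ of rank $2$ such that, outside $S$, the map $f$ restricts to an orientation-preserving local diffeomorphism on the leaves.
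\end{lemma}

\begin{proof}
For $s>0$ put
\[
a(s)=s^2e^{-1/s}\;,\qquad b(s)=\exp(-e^{1/s})\,a(s)\;.
\]
Both functions are positive and vanish to infinite order at $0$. Since $(b/a)'=b/a^2$, we have $[a\,\partial_s,b\,\partial_s]=b\,\partial_s$. In the coordinates of a hyperbolic fold, define the smooth vector fields
\begin{align*}
X&=\partial_\theta+X_P+a(|x|)\,\partial_{|x|}+a(|y|)\,\partial_{|y|}\;,\\
Y&=Y_P-b(|x|)\,\partial_{|x|}+b(|y|)\,\partial_{|y|}\;.
\end{align*}
They are everywhere independent and satisfy $[X,Y]=Y$, so they span a foliation. We have $X\theta=1$ and $Y\theta=0$, while $Y(|y|^2-|x|^2)>0$ outside $S$. So $f$ is a local diffeomorphism on the leaves outside $S$, and we orient the foliation by $\pm X\wedge Y$ according to the orientation of $\iota$.

Choose a $1$-form $\lambda$ with $\lambda(X)=0$ and $\lambda(Y)=-1$. Then $\d\lambda(X,Y)=1$, so $\pm\d\lambda$ is positive on the leaves.
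\end{proof}

The set $f(S)$ is a finite union of transverse closed curves. By adding arcs, we include it in a finite connected graph $\Gamma\subset\R^2$ with smooth edges.

\begin{lemma}\label{lem:thicken}
There is a foliation on a neighborhood of $f^{-1}(\Gamma)$ that agrees with $\cF_0$ near $S$ and is transverse to the fibers of $f$ outside $S$.
\end{lemma}

\begin{proof}
On $M\setminus S$, where $f$ is a submersion, choose a plane field $H$ complementary to $\ker\d f$ and tangent to $\cF_0$ near $S$.

Let $c$ be a vertex of $\Gamma$. Lift to $H$ the short radial segments issuing from $c$, starting at the points of $f^{-1}(c)\setminus S$. They sweep out discs, which foliate a neighborhood of $f^{-1}(c)\setminus S$. Wherever $H$ is integrable these discs are tangent to $H$, so this germ agrees with $\cF_0$ near $S$. We thus obtain a foliation near the union of $S$ and the fibers over the vertices. Change $H$ so that it is tangent to this foliation on a smaller neighborhood of that set.

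Let $e$ be an open edge. The plane field $H$ induces a line field on the hypersurface $f^{-1}(e)\setminus S$. Push its integral curves along the lifts to $H$ of short segments transverse to $e$. This gives a foliation near the hypersurface, transverse to the fibers and again tangent to $H$ wherever $H$ is integrable. So it agrees with the germs already constructed, and all these germs glue along the compact set $f^{-1}(\Gamma)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Let $\dim M=q+2$, with $q\geq 11$ odd, and take $f$, $S$ and $\Gamma$ as in Section~\ref{sec:folds}. Since $f$ is proper, the foliation of Lemma~\ref{lem:thicken} is defined over a whole neighborhood of $\Gamma$. Outside $S$ we orient it by $f$.

Over each component of $\R^2\setminus\Gamma$, the map $f$ is a fiber bundle. Over the unbounded component its fiber is empty. The bounded components are open discs, because $\Gamma$ is connected. In each of them choose a smooth closed disc $D_i$ so large that the foliation is defined over the complement of the interiors of the $D_i$.

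Each component of $f^{-1}(D_i)$ is a hole whose core is closed, connected and of odd dimension $q$. Fill all these holes by Proposition~\ref{prop:filling}. We obtain an oriented foliation $\cF$ of $M$.

By Sullivan's theorem \cite{Sul76}, some exact $2$-form is positive on the leaves of $\cF$ provided that $\cF$ has no non-zero foliation cycle, that is, no non-zero transverse invariant measure. Let $\mathbf z$ be a foliation cycle. It vanishes on exact forms, and its support is a union of leaves. If a form is non-negative on $\cF$ and is annihilated by $\mathbf z$, then its restriction to $\cF$ vanishes on $\supp\mathbf z$.

Let $\sigma$ be a non-negative $2$-form on $\R^2$ that vanishes exactly on $\bigcup_iD_i$. Then $f^*\sigma$ is exact. It is non-negative on $\cF$, and positive outside $S$ and the holes. Hence
\[
\supp\mathbf z\subset S\cup\bigcup_if^{-1}(D_i)\;.
\]
A leaf that meets a hole meets its boundary, and crosses there into the region where $f^*\sigma$ is positive. Therefore $\supp\mathbf z\subset S$.

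By Lemma~\ref{lem:local} and a cut-off, there is a $1$-form $\lambda$ on $M$ such that $\d\lambda$ is positive on $\cF$ along $S$. Since $\mathbf z(\d\lambda)=0$, we conclude that $\mathbf z=0$. \qed

\section{Spheres}

We finally prove Theorem~\ref{thm:spheres}. Call $(X,Y)$ an \emph{affine pair} if $X$ and $Y$ are everywhere independent vector fields with $[X,Y]=Y$. On a closed manifold, such a pair generates a locally free action of the affine group. Its orbits form an exact symplectic foliation, by the last step in the proof of Lemma~\ref{lem:local}.

The next lemma is modelled on the join construction for vector fields on spheres \cite{Jam}.

\begin{lemma}\label{lem:join}
Let $W_1$ and $W_2$ be compact manifolds whose boundaries carry affine pairs $(X_i,Y_i)$. Then $\partial(W_1\times W_2)$, with its corners smoothed, carries an affine pair.
\end{lemma}

\begin{proof}
Write
\[
\partial(W_1\times W_2)=(\partial W_1\times W_2)\cup(\partial W_1\times\partial W_2\times[0,1])\cup(W_1\times\partial W_2)\;.
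\]
Use $(X_1,Y_1)$ on the first piece and $(X_2,Y_2)$ on the last. On the middle piece put
\[
X=a_1(t)X_1+a_2(t)X_2\;,\qquad Y=b_1(t)Y_1+b_2(t)Y_2\;.
\]
Here $a_1$ and $b_1$ equal $1$ on $[0,\frac23]$ and vanish near $1$, while $a_2$ and $b_2$ equal $1$ on $[\frac13,1]$ and vanish near $0$. We also require $a_i=1$ on the support of $b_i$. Then $[X,Y]=\sum_i a_ib_iY_i=Y$. The two fields are independent because, for every $t$, some $i$ has $a_i(t)=b_i(t)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
The tangent bundle of a rank $2$ foliation of $\S^m$, $m\geq3$, is trivial. So $\S^m$ has two independent vector fields, which forces $m\equiv3\pmod4$ \cite{Ada}. Theorem~\ref{thm:novikov} excludes $m=3$.

Conversely, the Brieskorn sphere $\Sigma(2,5,7)$ is a quotient of $\widetilde{\mathrm{SL}}_2(\R)$ by a cocompact lattice \cite{Mil75}, so it carries an affine pair of left-invariant vector fields. It also bounds a compact contractible $4$-manifold $W$ \cite{AK}. By Lemma~\ref{lem:join} and induction, $\partial(W^k)$ carries an affine pair for every $k$.

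For $k\geq2$, this boundary is simply connected by van Kampen's theorem. As $W^k$ is contractible and has dimension $4k\geq8$, the h-cobordism theorem \cite{Mil65} shows that it is a ball. Hence $\partial(W^k)$ is diffeomorphic to $\S^{4k-1}$.
\end{proof}

\end{document}
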